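\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\A}{\mathbb{A}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fq}{\mathfrak{q}}\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}\newcommand{\fp}{\mathfrak{p}}\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fsl}{\mathfrak{sl}}\newcommand{\cR}{\mathcal{R}}\newcommand{\sG}{\mathsf{G}}
\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\eop}{\hfill$\square$\medskip}

\title{Automorphic isolation of cohomological representations}
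\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $G$ be a connected semisimple group over $\Q$, and let $\widehat G$ be the unitary dual of $G(\R)^0$ with its Fell topology. The {\it automorphic dual} $\widehat G_{\Aut}$ of Burger and Sarnak \cite{BS} is the closure of the union of the supports of the representations $L^2(\Gamma\backslash G(\R)^0)$, where $\Gamma$ runs over the congruence subgroups. When property (T) fails, the trivial representation is not isolated in $\widehat G$. It is nevertheless always isolated in $\widehat G_{\Aut}$. This is property $\tau$, whose proof was begun by Selberg and completed by Clozel \cite{Cl}. It says that the Laplacian on functions has a spectral gap which is uniform over congruence quotients.

For differential forms, the role of the trivial representation is played by the {\it cohomological representations} $A_\fq$ of Vogan and Zuckerman \cite{VZ}. Here $\fq=\fl+\fu$ is a $\theta$-stable parabolic subalgebra. We always take it {\it reduced}, meaning that its Levi subgroup $L$ has no compact simple factor. The representation $A_\fq=\cR_\fq(1_L)$ is cohomologically induced from the trivial representation of $L$, and its cohomology begins in degree $R(\fq)=\dim(\fu\cap\fp)$.

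Vogan \cite{V3} determined which $A_\fq$ are isolated in $\widehat G$. Every failure comes from a factor $SO(n,1)$ or $SU(n,1)$, $n\geq1$, of $L$ or of a slightly larger Levi subgroup. A factor $SO(1,1)$, that is, a non-compact centre, gives deformations $\cR_\fq(\chi)$ by unitary characters, and Eisenstein series show that these can be automorphic. Bergeron \cite[\S3]{Be} conjectured that no other deformation is.

\begin{conj}[Bergeron]\label{conj}
\begin{enumerate}
\item If the centre of $L$ is compact, then $A_\fq$ is {\bf isolated} in $\{A_\fq\}\cup\widehat G_{\Aut}$.
\item In all cases $A_\fq$ is {\bf isolated under the condition $d=0$}: it is not a limit of other members of $\widehat G_{\Aut}$ whose $(\fg,K)$-cochains of degree $R(\fq)$ are all closed.
\end{enumerate}
\end{conj}

The paper \cite{Be} proves this for one holomorphic representation of certain forms of $SU(n,2)$. For $GL(n)$ it follows from the bounds of Luo, Rudnick and Sarnak \cite{LRS,MS}. Using Arthur's transfer to $GL(n)$, Bergeron and Clozel treated non-trialitarian orthogonal groups over totally real fields \cite{BC2}, and then complex and quaternionic hyperbolic manifolds \cite{BC3}. In view of \cite{Sh}, one expects their method to cover the other isometry groups of bilinear and Hermitian forms. For exceptional groups we know of no result beyond Vogan's theorem and property $\tau$.

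We give an argument that applies to all groups. Say that a simple factor is {\it of type E or F} if its absolute root system is $E_6$, $E_7$, $E_8$ or $F_4$.

\begin{thm}\label{T1}
Conjecture \ref{conj} holds for every semisimple group over $\Q$ that has no factor of type E or F.
\end{thm}

This includes all forms of the groups of type $A$, $B$, $C$, $D$, the trialitarian ones among them, and all forms of $G_2$. In the remaining types only the smallest groups of rank one escape us. Call a simple ideal of the real Lie algebra $\fl_0$ of $L$ {\it critical} if it is isomorphic to $\fsl_2(\R)$ or $\fsl_2(\C)$ and lies in a factor of type E or F. Call $\fq$ {\it critical} if there is a $\theta$-stable parabolic subalgebra $\fq'\supseteq\fq$ such that $\fl'_0=\fl_0+\fs$ for a critical ideal $\fs$ of $\fl'_0$. The case $\fq'=\fq$ is allowed.

\begin{thm}\label{T2}
Let $G$ be {\bf any} semisimple group over $\Q$, and suppose that $\fq$ is not critical. Then $A_\fq$ has a neighbourhood in which every member of $\widehat G_{\Aut}$ is of the form $\cR_\fq(\chi)$, with $\chi$ a unitary character of $L$. This neighbourhood does not depend on the $\Q$-structure. Both parts of Conjecture \ref{conj} hold for $A_\fq$.
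\end{thm}

More precisely, the complementary series of $SO(n,1)$ with $n\geq4$ and of $SU(n,1)$ with $n\geq2$ never produce automorphic representations accumulating at a cohomological one. This holds for every group and every coefficient system (Theorem \ref{struct}).

Take for example the rank one form of $F_4$. Its cohomological representations of degrees $5$ and $6$ have Levi subgroups with a factor $SO(6,1)$, $SO(4,1)$ or $SU(2,1)$. None of them is isolated in the unitary dual, and all of them are isolated from the automorphic dual.

Here is the geometric form of these results. For a symmetric space $X$ of non-compact type, let $k(X)$ be the least value of $R(\fq)$ among those $\fq$ for which $L$ has a non-compact centre or $\fl_0$ has a critical ideal. Put $k(X)=\infty$ if there is no such $\fq$.

\begin{thm}\label{T3}
There is $\varepsilon(X)>0$ with the following property. For every congruence quotient $\Gamma\backslash X$ and every $k$ with $\min(k,\dim X-k)<k(X)$, the Laplacian on square-integrable $k$-forms has no spectrum in $\left]0,\varepsilon(X)\right[$.
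\end{thm}

There is thus a uniform gap in {\bf all degrees} when the isometry group of $X$ has a discrete series and no factor of type E or F. This applies to all Shimura varieties of classical type and to the quotients of $G_2/SO(4)$. For the Cayley hyperbolic plane we obtain a gap when $k\neq7,8,9$, and for trialitarian hyperbolic $7$-manifolds when $k\neq3,4$.

We do not prove the conjecture for critical $\fq$. The missing ingredient is described at the end of \S4.

\medskip

The proof transfers infinitesimal characters rather than representations. An infinitesimal character near that of $A_\fq$ remembers which factors of the Levi subgroup have been deformed (\S1). We consider a smallest group whose automorphic spectrum contains a forbidden one (\S2). All endoscopic contributions to that part of the spectrum vanish, so the stable trace formula is there a {\it positive} sum of characters. Positivity lets us pass to the split group over a totally imaginary field (\S3). The Levi subgroups are then complex, and every complex simple group other than those of type $A_1$ has property (T). Bounds towards the Ramanujan conjecture are needed only for the factors of type $A_1$.

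Following infinitesimal characters down chains of endoscopic groups is the method of \cite{BC2}; see also \cite{Fe}. Base change was used for property $\tau$ in \cite{Cl} and for trialitarian groups in \cite{BC4}. Positivity as a guard against cancellation is familiar from \cite{Ar2,La}. Like \cite{BC2,BC3}, our results rest on the stabilization of the ordinary and twisted trace formulas \cite{Ar1,MW2}, and hence on the weighted fundamental lemma. That lemma is proved in \cite{CL} for split groups, and in the generality required by \cite{MW2} in the recent preprint \cite{HD}.

\section{The unitary dual near a cohomological representation}

In this section $\sG$ is a connected linear semisimple Lie group, $K$ is a maximal compact subgroup, and $\fg=\mathfrak k+\fp$ is the complexified Cartan decomposition. An infinitesimal character is a Weyl group orbit of weights. Real parts are taken with respect to the real span of the roots. A weight $\Lambda$ is {\it regular integral} if $\langle\Lambda,\alpha^\vee\rangle$ is a non-zero integer for every root $\alpha$.

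We normalize $\cR_\fq$ so that it adds $\rho(\fu)$ to infinitesimal characters. An $(\fl,L\cap K)$-module of finite length and infinitesimal character $\lambda$ is in the {\it good range} if $\re\langle\lambda+\rho(\fu),\alpha^\vee\rangle>0$ for all roots $\alpha$ of $\fu$. We use three known facts.

\begin{description}
\item[(C1)] In the good range $\cR_\fq$ is exact, can be performed in stages, and preserves irreducibility. An irreducible $Y$ is unitary if and only if $\cR_\fq Y$ is. The restriction of $\cR_\fq Y$ to $K$ depends only on that of $Y$ to $L\cap K$. See \cite{V2,KV}.
\item[(C2)] An irreducible unitary representation with regular integral infinitesimal character is of the form $\cR_\fq(\chi)$, with $\fq$ reduced and $\chi$ a unitary character in the good range \cite{SR}.
\item[(C3)] The representation $A_\fq$ is the only irreducible unitary representation of infinitesimal character $\rho$ that contains the $K$-type $\mu(\fq)$ of highest weight $2\rho(\fu\cap\fp)$. It determines the reduced subalgebra $\fq$ up to conjugation by $K$. The space $C^k(A_\fq)=\mathrm{Hom}_K(\bigwedge^k\fp,A_\fq)$ is non-zero for $k=R(\fq)$, and is zero if $\min(k,\dim\fp-k)<R(\fq)$. See \cite{VZ} and \cite[\S1]{Be}.
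\end{description}

For a simple Lie algebra $\fs$ of real rank one, write $\rho_\fs$ for the half-sum of its positive restricted roots, counted with multiplicity. Write $J_\fs(\nu)$ for its irreducible spherical representation of parameter $\nu$, so that $J_\fs(\rho_\fs)$ is trivial. The next proposition is essentially contained in \cite{V3}.

\begin{prop}\label{local}
Let $(\pi_j)$ be a sequence of irreducible unitary representations whose infinitesimal characters tend to a regular integral one, $\Lambda$. After passing to a subsequence,
\begin{equation}\label{shape}
\pi_j\cong\cR_\fq(\chi\otimes\tau_j),\qquad
\tau_j=\chi_j\otimes\bigotimes_{\fs\in\Sigma}J_\fs\big((1-t_{j,\fs})\rho_\fs\big).
\end{equation}
Here $\fq$ is reduced, $\chi$ is a unitary character such that $\cR_\fq(\chi)$ has infinitesimal character $\Lambda$, and $\chi$ and the $\chi\otimes\tau_j$ are in the good range. The $\chi_j\to1$ are unitary characters trivial on $L\cap K$. The set $\Sigma$ consists of simple ideals of $\fl_0$ of real rank one, and the $t_{j,\fs}$ are positive and tend to $0$.

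Let $\lambda_j\to\Lambda$ represent the infinitesimal character of $\pi_j$, and order the roots by $\Lambda$. Then $\Lambda-\re\lambda_j$ is a linear combination, with {\bf strictly positive} coefficients, of {\bf all} the simple roots of the algebras $\fs\otimes\C$, $\fs\in\Sigma$. These roots satisfy $\langle\Lambda,\alpha^\vee\rangle=1$.
\end{prop}

\pf We use the classification of \cite[Chapter 6]{V1}. Every irreducible representation is of the form $\overline X(\sigma,\nu;\mu)$. This is the subquotient of $\mathrm{ind}_{MAN}^{\sG}(\sigma\otimes e^\nu)$ that contains a given lowest $K$-type $\mu$, where $\sigma$ belongs to the discrete series of $M$. The $K$-type $\mu$ has multiplicity one, and $(MA,\sigma,\nu)$ is unique up to conjugation.

The infinitesimal characters are bounded. We may therefore assume that $\pi_j=\overline X(\sigma,\nu_j;\mu)$, with $MA$, $\sigma$, $\mu$ fixed and $\nu_j\to\nu$. Consider the trace of the compression of the induced representation to its $\mu$-isotypic subspace. This function on $\sG$ is a sum of diagonal matrix coefficients of $\overline X$, and it depends continuously on the parameter. It is positive definite at each $\nu_j$, hence at $\nu$. So $\overline X(\sigma,\nu;\mu)$ is unitary, and by (C2) it equals some $\cR_\fq(\chi)$.

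The parameters of $\cR_\fq(\chi)$ are known \cite[\S6]{VZ}. After conjugation, $A$ is the split component of a minimal parabolic subgroup of $L$, and $\nu$ is the half-sum $\rho_L$ of the positive restricted roots of $L$. Moreover, for $\nu'$ near $\rho_L$,
$$\overline X(\sigma,\nu';\mu)\cong\cR_\fq(\chi\otimes J_L(\nu')),$$
where $J_L(\nu')$ is the irreducible spherical representation of $L$ of parameter $\nu'$. This is the correspondence of \cite[\S4]{SV}, recalled in \cite[\S1]{Be}.

By (C1), $\tau_j=J_L(\nu_j)$ is unitary. It tends to the trivial representation. By property (T), it is eventually trivial on each simple factor of real rank at least $2$. On the centre it is a unitary character. On a factor $\fs$ of real rank one its parameter lies in $i\R\rho_\fs\cup[-\rho_\fs,\rho_\fs]$ and tends to $\rho_\fs$. A further extraction gives (\ref{shape}), together with
$$\Lambda-\re\lambda_j=\sum_{\fs\in\Sigma}t_{j,\fs}\,\rho_\fs .$$

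Here $\Lambda=d\chi+\rho(\fu)+\rho(\fl)$, for a positive system of $\fl$ compatible with the restricted roots. The simple roots of $\fl$ therefore satisfy $\langle\Lambda,\alpha^\vee\rangle=1$. If $\fs\otimes\C$ is simple, then $\rho_\fs$ is a non-zero dominant vector in the span of its roots, so all its coefficients on the simple roots are positive. Otherwise $\fs=\fsl_2(\C)$, and $\rho_\fs$ is half the sum of the two simple roots. \eop

\section{Tame infinitesimal characters}

Let $G$ now be a connected reductive group over a number field $F$, and put $G_\infty=G(F\otimes\R)$. The root datum $(\mathcal X,\Phi,\mathcal X^\vee,\Phi^\vee)$ of the complexification of $G_\infty$ is a direct sum of components $(\mathcal X_\iota,\Phi_\iota,\dots)$ indexed by the embeddings $\iota:F\to\C$. Infinitesimal characters of $G_\infty$ are Weyl group orbits in $\mathcal X\otimes\C$, and real parts refer to $\mathcal X\otimes\R$.

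We say that $\lambda$ {\it occurs discretely} in $G$ if it is the infinitesimal character of an automorphic representation that has a unitary central character and is square-integrable modulo the centre. We say that $\lambda$ {\it occurs} in $G$ if some Weyl conjugate of it occurs discretely in a Levi subgroup of $G$ over $F$, possibly $G$ itself.

Fix integers $r\geq4$ and $B\geq1$. {\it In \S\S2 and 3, all groups have absolute semisimple rank at most $r$ over the number field on which they are considered.} We also fix a real number
$$0<\delta\leq\frac1{(2r+1)^2+1}.$$
It will be decreased twice, in Lemmas \ref{sub} and \ref{complex}, in terms of $r$ and $B$ only.

Call $\lambda\in\mathcal X\otimes\C$ {\it close} if each $\langle\lambda,\alpha^\vee\rangle$ lies at distance $<\delta$ from an integer $n_\alpha$ with $0<|n_\alpha|\leq B$. Since $3\delta<1$, the $n_\alpha$ are additive in $\alpha^\vee$. There are then unique vectors $\Lambda$ and $e$ in $\R\Phi$ such that
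$$\langle\Lambda,\alpha^\vee\rangle=n_\alpha,\qquad
\langle e,\alpha^\vee\rangle=n_\alpha-\re\langle\lambda,\alpha^\vee\rangle .$$
We call $e$ the {\it defect} of $\lambda$. It is {\it elementary} if
\begin{equation}\label{elem}
e=\sum_{\alpha\in S}t_\alpha\alpha\qquad(t_\alpha>0),
\end{equation}
where $S$ is a set, possibly empty, of pairwise orthogonal roots with $n_\alpha=1$. Such roots are simple for the order defined by $\Lambda$.

Finally, we say that $\lambda$ is {\bf tame} if it satisfies two conditions.
\begin{description}
\item[(T1)] $\re\langle\lambda,y\rangle\in\frac12\Z$ for every $y\in\mathcal X^\vee$ orthogonal to all the roots.
\item[(T2)] If $\lambda$ is close, then its defect is elementary, and $S$ lies in the components of type E or F.
\end{description}
Closeness is an open condition, and the defects allowed in (T2) form a finite union of closed cones. Tameness is therefore a closed condition. Condition (T1) holds for any representation with a unitary central character, as one checks on the tori $\R^\times$, $U(1)$ and $\C^\times$.

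\begin{thm}\label{tame}
If $\delta$ is small enough in terms of $r$ and $B$, then for every $F$ and $G$, every infinitesimal character that occurs in $G$ is tame.
\end{thm}

The proof is completed in \S3. We collect here the steps that do not compare trace formulas.

\begin{lem}\label{sub}
Let $\Phi'\subset\Phi$ be stable under its own reflections. If $\lambda$ is tame for the root datum $(\mathcal X,\Phi',\mathcal X^\vee,\Phi'^\vee)$, then it is tame for $(\mathcal X,\Phi,\mathcal X^\vee,\Phi^\vee)$.
\end{lem}

\pf Condition (T1) is clear. Suppose that $\lambda$ is close for $\Phi$, with defect $e$. It is then close for $\Phi'$, with the same integers $n_\alpha$.

Let $y\in\Z\Phi_\iota^\vee$ be orthogonal to $\Phi'$. By (T1) for $\Phi'$,
$$\langle e,y\rangle=\langle\Lambda,y\rangle-\re\langle\lambda,y\rangle\in\tfrac12\Z .$$
There are only finitely many pairs $(\Phi_\iota,\Phi'\cap\Phi_\iota)$ of rank at most $r$. For each pair fix a basis of the lattice of these $y$. If $\delta$ is small, then $|\langle e,y\rangle|<\frac12$ on these bases, and so $\langle e,y\rangle=0$. It follows that $e\in\R\Phi'$, and $e$ is also the defect for $\Phi'$. Finally, a component of $\Phi'$ of type E or F lies in a component of $\Phi$ of type E or F. \eop

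\begin{lem}\label{complex}
Suppose that $F$ is totally imaginary and $G$ is semisimple. Let $\pi$ be an irreducible unitary representation of $G_\infty$ whose infinitesimal character is close. Then the defect is elementary. If $G$ is simply connected, the central elements of order $2$ act trivially on $\pi$.
\end{lem}

\pf We may work at one place and assume that $G$ is simply connected. There are finitely many possibilities for the group $G(\C)$ and for $\Lambda$. If no $\delta$ gave the first assertion, we would obtain a sequence as in Proposition \ref{local} in which no defect is elementary.

But $L$ is the centralizer of an element of a complex Lie algebra, so it is a complex group. Each $\fs\in\Sigma$ is then $\fsl_2(\C)$, and $\fs\otimes\C$ is of type $A_1\times A_1$. Proposition \ref{local} shows that the defects are elementary, a contradiction.

For the second assertion, realize $\pi$ as a subquotient of the principal series induced from a character $t^{\lambda_1}\bar t^{\lambda_2}$ of a maximal torus. Its infinitesimal character is $(\lambda_1,\lambda_2)$, and its central character is given by the integral weight $\lambda_1-\lambda_2$. By closeness this weight equals $\Lambda_1-\Lambda_2$. Since $\pi$ is Hermitian, $\lambda_2$ is conjugate to $-\overline{\lambda_1}$, and so $\Lambda_2$ is conjugate to $-\Lambda_1$. Thus $\Lambda_1-\Lambda_2\equiv2\Lambda_1$ modulo the root lattice. \eop

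\begin{prop}\label{classical}
Suppose that $F$ is totally imaginary. Let $G$ be $GL(n)$, or a split simple group $Sp(2n)$, $SO(2n+1)$ or $SO(2n)$ with $n\geq2$. If $\lambda$ is close and occurs discretely in $G$, then its defect is zero.
\end{prop}

\pf Let $N\leq2r+1$ be the dimension of the standard representation of the dual group. The image of $\lambda$ under this representation occurs in $GL(N)$. This is Arthur's transfer \cite[Theorem 1.5.2]{Ar2}; see \cite{Sh} for a shorter proof that keeps track of infinitesimal characters.

By \cite{MW1}, an infinitesimal character occurring in $GL(N)$ is assembled from those of representations $\sigma|\det|^k$, where $\sigma$ is unitary cuspidal on some $GL(m)$ and $k\in\frac12\Z$. At a complex place, $\sigma$ is induced from unitary characters and from pairs $\xi|\cdot|_\C^{\pm s}$, with $\xi$ unitary and $0<s\leq\frac12-\frac1{m^2+1}$. This is the bound of \cite{LRS}, extended to ramified places in \cite{MS} and \cite[Chapter 7]{BC1}.

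Fix an embedding $\iota$. The real parts of the $N$ coordinates of the image of $\lambda_\iota$ then consist of elements of $\frac12\Z$ and of pairs
\begin{equation}\label{pair}
\{a+s,\;a-s\},\qquad a\in\tfrac12\Z,\quad 0<s\leq\tfrac12-\delta .
\end{equation}

Let $G=GL(n)$. A pair would give a coroot on which $\re\lambda$ takes the value $2s\in\left]0,1-2\delta\right]$, contrary to closeness. Hence all the $\langle e,\alpha^\vee\rangle$ lie in $\frac12\Z$, and $e=0$.

In the other cases write $\re\lambda_\iota=(x_1,\dots,x_n)$. The $N$ real parts are the $\pm x_i$, together with $0$ in the symplectic case. Closeness gives $|x_i-\Lambda_i|<\delta$ and $\Lambda_i\in\frac12\Z$. Both members of a pair (\ref{pair}) must therefore lie within $\delta$ of $a$, so two coordinates of the image of $\Lambda_\iota$ are equal.

Since $\Lambda$ is regular, this happens only in $SO(2n)$, for the two coordinates $\pm\Lambda_i$ with $\Lambda_i=0$. Thus $x_i=\Lambda_i$ whenever $\Lambda_i\neq0$, and $e_\iota$ is orthogonal to $\Lambda_\iota$. By Lemma \ref{complex}, $e_\iota$ is a positive combination of roots whose scalar products with $\Lambda_\iota$ are positive. Hence $e_\iota=0$. \eop

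We also need some standard remarks on isogenies.

\begin{lem}\label{isog}
\begin{enumerate}
\item Suppose that $G'\to G$ induces an isomorphism of adjoint groups. If $\lambda$ occurs (discretely) in $G$, then its pull-back occurs (discretely) in $G'$.
\item Let $F$ be totally imaginary. An infinitesimal character occurring discretely in $SL(n)$ is the pull-back of one occurring discretely in $GL(n)$.
\item Let $F$ be totally imaginary, and let $Z_0$ be the kernel of $\mathrm{Spin}(n)\to SO(n)$. If a representation in the discrete spectrum of $\mathrm{Spin}(n)$ is trivial on $Z_0(\A_F)$, then its infinitesimal character occurs discretely in $SO(n)$.
\end{enumerate}
\end{lem}

\pf Discrete occurrence amounts to the existence of a non-zero automorphic form $\varphi$ on $\Gamma\backslash G_\infty^0$, for some congruence subgroup $\Gamma$, which has the given infinitesimal character and a unitary central character, and is square-integrable modulo the centre. For 1, pull back $\varphi$, on $G$ or on a Levi subgroup.

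For 2, let $U$ be a torsion-free group of units of finite index. By Chevalley's theorem on congruence subgroups of the units, $U\Gamma$ contains a congruence subgroup of $GL(n)$. Extend $\varphi$ by a unitary character of the centre which is trivial on $U$ and prolongs the central character of $\varphi$.

For 3, we may take $\Gamma$ to be defined by a compact open subgroup containing $Z_0(\A_{F,f})$. This subgroup contains the inverse image of a compact open subgroup $K'$ of $SO(n,\A_{F,f})$. The spinor norms of the elements of $SO(n,F)\cap K'$ form a finite subgroup of $F^\times/F^{\times2}$. Each non-trivial class remains non-trivial at some finite place, so this subgroup becomes trivial when $K'$ is shrunk. Then $SO(n,F)\cap K'$ lies in the image of $\Gamma$, and $\varphi$ descends. \eop

\section{Transfer of infinitesimal characters}

\paragraph{The stabilized trace formula.} In this section a hat denotes a Langlands dual group. Let $\widetilde G=G\vartheta$, where $\vartheta$ is the identity or one of the two automorphisms introduced below. Let $I_\lambda^{\widetilde G}$ be the component of infinitesimal character $\lambda$ in the discrete part of the trace formula. It is a linear combination of traces on representations induced from the discrete spectra of Levi subgroups. It vanishes unless $\lambda$ occurs in $G$. If no conjugate of $\lambda$ occurs in a proper Levi subgroup, it is just the trace on the $\lambda$-component $L^2_{\rm disc}(G)_\lambda$ of the discrete spectrum.

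For each elliptic endoscopic datum of $\widetilde G$, with group $H$, choose auxiliary data of unitary type, with $z$-extension $H_1$. For test functions that are $K$-finite at infinity, the stabilization reads
\begin{equation}\label{stab}
I^{\widetilde G}_\lambda(f)=\sum_H i(\widetilde G,H)\sum_{\lambda_1\mapsto\lambda}S^{H_1}_{\lambda_1}(f^{H_1}),
\qquad i(\widetilde G,H)>0 .
\end{equation}
See \cite{Ar1} and \cite[Chapter X]{MW2}; this refinement by infinitesimal characters is formula (2) in the introduction to that chapter, summed over Hecke eigenvalues. The $S^{H_1}_{\lambda_1}$ are stable linear combinations of characters. When $\vartheta=1$, one term belongs to the quasi-split inner form $G^*$, and the other groups $H$ have fewer roots than $G$. For quasi-split groups, (\ref{stab}) is the inductive definition of $S_\lambda$. The same holds with a fixed unitary character on a central torus, as is required for the groups $H_1$.

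The relation $\lambda_1\mapsto\lambda$ is the one given by Langlands parameters \cite[I.2.8]{MW2}. Over $W_\C=\C^\times$, the $L$-group of the endoscopic datum is $\widehat H\times W_\C$. Its embedding in ${}^LH_1$ sends $z\in W_\C$ to $(z^d\bar z^{d'},z)$, where $z\mapsto z^d\bar z^{d'}$ is a bounded homomorphism into the centre of $\widehat H_1$. Then $\lambda$ is the image of
$$\lambda_H=\lambda_1-d$$
under the inclusion of dual groups. The vector $d$ is orthogonal to the coroots of $H_1$. Since $d-d'$ is integral and $d+d'$ is imaginary, $2\re d$ is integral. Also, a central cocharacter of $H$ lifts to a central cocharacter of $H_1$. Consequently
\begin{equation}\label{shift}
\lambda_1\text{ tame for }H_1\ \Longrightarrow\ \lambda_H\text{ tame for }H .
\end{equation}

\paragraph{A minimal counterexample.} We order groups by their absolute root systems. Those whose components are all of type $A$, $B$, $C$ or $D$ come before all others. Within each of these two classes we order by the number of roots. Proper subsystems are then smaller, and $D_4$ is smaller than $G_2$.

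Suppose that Theorem \ref{tame} fails for our $\delta$. A {\it minimal counterexample} is a triple $(F,G,\lambda)$ such that $\lambda$ occurs in $G$ and is not tame, while the theorem holds for all smaller groups over all number fields. By Lemma \ref{sub}, no conjugate of $\lambda$ occurs in a proper Levi subgroup. So $\lambda$ occurs discretely and satisfies (T1). It is therefore close and violates (T2).

Condition (T2) can be tested on each simple factor of the simply connected cover of the derived group. By Lemma \ref{isog}, and after changing $F$, we may assume that $G$ is absolutely simple and simply connected. We do so from now on.

\begin{lem}\label{min}
Let $(F,G,\lambda)$ be a minimal counterexample.
\begin{enumerate}
\item If $H_1$ is quasi-split and smaller than $G$, and if $S^{H_1}_{\lambda_1}\neq0$, then $\lambda_1$ is tame.
\item The triple $(F,G^*,\lambda)$ is a minimal counterexample, and $S^{G^*}_\lambda$ is the character of the non-zero representation $L^2_{\rm disc}(G^*)_\lambda$.
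\end{enumerate}
\end{lem}

\pf We prove 1 by induction on the number of roots. Apply (\ref{stab}) to $H_1$. If $I^{H_1}_{\lambda_1}\neq0$, then $\lambda_1$ occurs in $H_1$ and is tame by minimality. Otherwise some proper endoscopic term is non-zero. We then conclude by the induction hypothesis, (\ref{shift}) and Lemma \ref{sub}.

Since $\lambda$ is not tame, the same three facts show that all proper endoscopic terms vanish in (\ref{stab}), for $G$ and for $G^*$. Hence $I^G_\lambda(f)=S^{G^*}_\lambda(f^{G^*})$ and $I^{G^*}_\lambda=S^{G^*}_\lambda$. The distribution $I^G_\lambda$ is the character of $L^2_{\rm disc}(G)_\lambda\neq0$. So $I^{G^*}_\lambda\neq0$, and $\lambda$ occurs in $G^*$. As before, no conjugate of it occurs in a proper Levi subgroup of $G^*$. This gives 2. \eop

\paragraph{Base change and triality.} Assume that $G$ is quasi-split. We consider two twisted spaces $\widetilde G'=G'\vartheta$.
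\begin{enumerate}
\item[(a)] $G'=\mathrm{Res}_{E/F}G$, where $E/F$ is cyclic of prime degree $\ell$, and $\vartheta$ generates the Galois group.
\item[(b)] $F$ is totally imaginary, $G$ is of type $G_2$, $G'$ is the split group $\mathrm{Spin}(8)$, and $\vartheta$ is a pinned automorphism of order $3$.
\end{enumerate}
In both cases $\widehat G'$ is adjoint, and ${}^LG$ is the group of fixed points of $\widehat\vartheta$ in ${}^LG'$. Thus $G$ is the group of the {\it principal} endoscopic datum of $\widetilde G'$.

Let $\widehat T'$ be the torus of the pinning, and let $\widehat T\subset\widehat G$ be its group of fixed points. The restrictions to $\widehat T$ of the roots of $\widehat G'$ are exactly the roots of $\widehat G$. The induced map $\lambda\mapsto\lambda'$ on infinitesimal characters is injective, because it takes dominant representatives to dominant representatives (order $\C$ lexicographically). In case (a), the component of $\lambda'$ at an embedding of $E$ is the component of $\lambda$ at its restriction to $F$.

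\begin{lem}\label{data}
The root datum of a non-principal endoscopic group of $\widetilde G'$ is obtained from that of $G$ by keeping a proper subset of the roots.
\end{lem}

\pf We may assume that $\widehat H$ is the connected centralizer of $s\widehat\vartheta$, with $s\in\widehat T'$. Then $\widehat T$ is a maximal torus of $\widehat H$, and the Weyl group of $\widehat H$ lies in that of $\widehat G$. The restricted root system is reduced. So the roots of $\widehat H$ are the restrictions of those roots $\beta$ of $\widehat G'$ for which $N\beta(s)=1$, where $N\beta$ is the sum of the $\widehat\vartheta$-orbit of $\beta$ \cite[\S\S1.1 and 1.3]{KS}.

Suppose that this holds for all $\beta$. The simple roots form a basis of the characters of $\widehat T'$, and $\widehat\vartheta$ permutes them. Hence $s\in(1-\widehat\vartheta)\widehat T'$. After conjugation $s=1$, and the datum is the principal one. \eop

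For the principal datum the transfer factors of \cite{KS} are constant. With suitable measures, functions $f'$ on $\widetilde G'(F_v)$ and $f$ on $G(F_v)$ therefore match under the following condition. The stable orbital integral of $f$ at a strongly regular $\gamma$ equals that of $f'$ at $\gamma'$ if $\gamma$ is a norm of $\gamma'$, and it vanishes if $\gamma$ is not a norm.

\begin{lem}\label{match}
\begin{enumerate}
\item Let $v$ be a finite place. The characteristic function of any sufficiently small compact open subgroup $K_v\subset G(F_v)$ matches some function $f'_v$.
\item Let $\Theta$ be the character of a non-zero unitary representation of $G_\infty$ of finite length, and suppose that $\Theta$ is stable. There are matching $K$-finite functions $f'_\infty$ and $f_\infty$ with $\Theta(f_\infty)\neq0$.
\end{enumerate}
\end{lem}

\pf In case (a), assertion 1 is in \cite[Chapter 3]{La}. The following descent argument covers both cases. The group $G'^{\vartheta}$ is connected and quasi-split. Let $\mathfrak t'$ be the Cartan subalgebra of the pinning of $G'$. The isomorphism $\mathfrak t'^{\vartheta}\to\mathfrak t'/(1-\vartheta)\mathfrak t'$ gives a bijection $Y\leftrightarrow Y^*$ between the regular semisimple stable classes in the Lie algebras of $G'^\vartheta$ and of $G$. For small $Y$, a norm of $\exp(Y)\vartheta$ is $\exp(Y^*)$.

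There is a test function $\phi$ whose stable orbital integral at $Y$ equals that of $1_{K_v}\circ\exp$ at $Y^*$. In case (a) this is clear, since $Y^*=\ell Y$. In case (b) the bijection is a non-standard endoscopic correspondence between two groups of type $G_2$. The existence of $\phi$ is then the non-standard transfer theorem \cite[\S\S1.7--1.8]{W}, \cite{Ngo}. We may truncate $\phi$ so that it is supported on elements with small eigenvalues.

By Harish-Chandra descent, there is a function $f'_v$, supported on the conjugates of the elements $\exp(Y)\vartheta$ with $Y$ small, whose orbital integrals at these elements are those of $\phi$. Two such elements are conjugate, or stably conjugate, exactly when the corresponding $Y$ are so under $G'^\vartheta$. Hence $f'_v$ matches $1_{K_v}$.

For 2, note that $\Theta(h*h^*)>0$ when $h$ is close enough to the Dirac measure at $1$. So the function $\Theta$ is non-zero at strongly regular elements arbitrarily close to $1$. These elements are norms: in case (a) they are $\ell$-th powers, and in case (b) the local fields are algebraically closed.

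By the Weyl integration formula, $f'_\infty\mapsto\Theta(f_\infty)$ is integration against a non-zero multiple of the composite of $\Theta$ with the norm. This function is locally integrable, because $|D|^{1/2}\Theta$ is locally bounded, $D$ being the Weyl discriminant. We thus have a non-zero distribution, and it is non-zero on some $K$-finite function. The transfer of a $K$-finite function can be chosen $K$-finite \cite[Chapter IV]{MW2}. \eop

\begin{prop}\label{transfer}
Let $(F,G,\lambda)$ be a minimal counterexample, with $G$ quasi-split.
\begin{enumerate}
\item In both cases, $\lambda'$ occurs in $G'$. In case (a), $(E,G,\lambda')$ is again a minimal counterexample.
\item Let $Z_0\subset G$ be a central subgroup of order $2$. For a suitable quadratic extension $E/F$, some representation in $L^2_{\rm disc}(G')_{\lambda'}$ is trivial on $Z_0(\A_{E,f})$.
\end{enumerate}
\end{prop}

\pf Apply (\ref{stab}) to $\widetilde G'$ and $\lambda'$. Suppose that a non-principal term $S^{H_1}_{\lambda_1}$ is non-zero. By Lemma \ref{data}, $H_1$ is smaller than $G$. By Lemma \ref{min} and (\ref{shift}), $\lambda_H$ is tame for $H$, and hence for $G$ by Lemma \ref{sub}. But $\lambda_H$ and $\lambda$ have the same image $\lambda'$, so they are conjugate under the Weyl group of $G$. This is impossible, since $\lambda$ is not tame.

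Only the principal term remains, and Lemma \ref{min} gives
\begin{equation}\label{pos}
I^{\widetilde G'}_{\lambda'}(f')=i(\widetilde G',G)\;\mathrm{tr}\big(f\mid L^2_{\rm disc}(G)_\lambda\big)
\end{equation}
for all matching functions $f'$ and $f$.

Choose an irreducible $\pi\subset L^2_{\rm disc}(G)_\lambda$. Outside a sufficiently large finite set of places, take the units of the spherical Hecke algebras. At the other finite places take the functions of Lemma \ref{match}, with $K_v$ so small that $\pi_v^{K_v}\neq0$. Then $f=f_\infty\otimes1_{K_f}$, with $\pi^{K_f}\neq0$.

As a distribution in $f_\infty$, the right side of (\ref{pos}) is a positive multiple of the character of $L^2_{\rm disc}(G)_\lambda^{K_f}$. This representation is non-zero. It has finite length by Harish-Chandra's finiteness theorem, and its character is stable by Lemma \ref{min}. Lemma \ref{match} now provides $f'_\infty$ for which (\ref{pos}) is non-zero. So $\lambda'$ occurs in $G'$. In case (a), $\lambda'$ is close and violates (T2), because it has the same components as $\lambda$. This proves 1.

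For 2, choose $E$ to be non-split at the finitely many finite places where $Z_0(F_v)$ acts non-trivially on $\pi_v$. At each finite place, average $f'_v$ over its translates by $Z_0(E\otimes F_v)$. This has the effect of averaging $1_{K_v}$ over the norms of $Z_0(E\otimes F_v)$. The group of norms is trivial if $v$ is non-split, and is $Z_0(F_v)$ if $v$ is split.

In either case the new $f_v$ is a positive multiple of the characteristic function of a compact open subgroup that fixes a non-zero vector of $\pi_v$. We can therefore make (\ref{pos}) non-zero with $f'$ invariant under $Z_0(\A_{E,f})$. Since $(E,G,\lambda')$ is a minimal counterexample, the left side is the trace of $f'$ on $L^2_{\rm disc}(G')_{\lambda'}$. This proves 2. \eop

\paragraph{End of the proof of Theorem \ref{tame}.} Take a minimal counterexample. By Lemma \ref{min} we may assume that $G$ is quasi-split. The Galois group of its splitting field is a subgroup of $\mathfrak S_3$. So that field, with $\sqrt{-1}$ adjoined, is reached by a tower of cyclic extensions of prime degree. By Proposition \ref{transfer} we may assume that $G$ is split and $F$ is totally imaginary. Recall that $\lambda$ is close and occurs discretely. We show that it satisfies (T2), which is a contradiction.

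{\it Types E and F.} The defect is elementary by Lemma \ref{complex}, and (T2) asks for nothing more.

{\it Types A and C.} The defect is zero by Proposition \ref{classical}, together with Lemma \ref{isog} in type $A$.

{\it Types B and D.} Let $Z_0$ be the kernel of $\mathrm{Spin}(n)\to SO(n)$. By the second part of Proposition \ref{transfer}, we may assume that $\lambda$ belongs to a discrete automorphic representation on which $Z_0(\A_{F,f})$ acts trivially. By Lemma \ref{complex}, $Z_0$ also acts trivially at infinity. So $\lambda$ occurs discretely in $SO(n)$ by Lemma \ref{isog}, and its defect is zero by Proposition \ref{classical}.

{\it Type $G_2$.} By Proposition \ref{transfer}, $\lambda'$ occurs in $\mathrm{Spin}(8)$. This group is smaller than $G$ in our order, so $\lambda'$ is tame. The values of $\lambda'$ on the coroots of $G'$ are exactly the values of $\lambda$ on the coroots of $G$. Hence $\lambda'$ is close, its defect is zero, and so is that of $\lambda$. \eop

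\section{Automorphic isolation}

We return to the Lie group $\sG$ of \S1. To obtain uniform statements we let the rational structure vary. Let $\mathcal A$ be the set of irreducible unitary representations of $\sG$ whose pull-back lies in $\widehat G_{\Aut}$, for some semisimple $\Q$-group $G$ and some surjection $G(\R)^0\to\sG$ with compact kernel.

\begin{thm}\label{struct}
Suppose that the representations $\pi_j$ of Proposition \ref{local} belong to $\mathcal A$. Then every ideal $\fs\in\Sigma$ is critical. In particular, $\Sigma$ is empty if $\sG$ has no factor of type E or F.
\end{thm}

\pf Choose $r\geq\max(4,\operatorname{rank}\fg)$ and $B=\max_\alpha|\langle\Lambda,\alpha^\vee\rangle|$, and take $\delta$ from Theorem \ref{tame}. Let $G$ be a $\Q$-group from which $\pi_j$ arises. By Langlands' spectral decomposition and the continuity of the infinitesimal character on the unitary dual, the infinitesimal character of the pull-back of $\pi_j$ is a limit of infinitesimal characters that occur in $G$.

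Write the simply connected cover of $G$ as $\prod_i\mathrm{Res}_{F_i/\Q}G_i$, with $G_i$ absolutely simple. Consider only the factors that map non-trivially to $\sG$. They have rank at most $r$. By Lemma \ref{isog}, Theorem \ref{tame} and the closedness of tameness, the component of our infinitesimal character on each of them is tame.

At the embeddings that belong to the compact kernel this component is $\rho$, whose values on coroots are bounded by $B$. So for large $j$ it is also close. Thus $\Lambda-\re\lambda_j$ is a combination of pairwise orthogonal simple roots in factors of type E or F.

By Proposition \ref{local}, every simple root of every $\fs\otimes\C$, $\fs\in\Sigma$, appears in this combination. Hence $\fs$ lies in a factor of type E or F, and $\fs\otimes\C$ is of type $A_1$ or $A_1\times A_1$. \eop

Suppose now that $\Lambda=\rho$, and write $\fq'$ for the parabolic subalgebra in (\ref{shape}). Then $\chi=1$. Let $\fs$ be $\fsl_2(\R)$ or $\fsl_2(\C)$. A spherical complementary series representation of $\fs$ has the same $K$-types as the direct sum of the cohomological representations of $\fs$. For $\fsl_2(\R)$ these are the trivial representation and the two discrete series of weight $\pm2$. For $\fsl_2(\C)$ they are the trivial representation and the tempered one whose $K$-types have dimensions $3,5,\dots$

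It follows from Theorem \ref{struct} and (C1) that
\begin{equation}\label{Ktypes}
\pi_j|_K\cong\bigoplus_{\fq_1}A_{\fq_1}|_K .
\end{equation}
Here $\fq_1\subset\fq'$ runs, up to conjugation by $L'\cap K$, over the subalgebras obtained by replacing some of the $\fs\otimes\C$, $\fs\in\Sigma$, by $\theta$-stable Borel subalgebras. All the $\fq_1$ are reduced.

\paragraph{Proof of Theorems \ref{T1} and \ref{T2}.} Take $\sG=G(\R)^0$, and let $\pi_j\in\mathcal A$ tend to $A_\fq$. After extraction, (\ref{shape}) and (\ref{Ktypes}) hold, and $\pi_j$ contains $\mu(\fq)$. So $\mu(\fq)$ appears in some $A_{\fq_1}$. By (C3) we may assume that $\fq=\fq_1$.

If $\Sigma$ contains an ideal $\fs$, then the parabolic subalgebra $\fq+\fs\otimes\C$ shows that $\fq$ is critical. Suppose that $\fq$ is not critical. Then $\Sigma$ is empty, $\fq'=\fq$, and $\pi_j\cong\cR_\fq(\chi_j)$, where $\chi_j$ is unitary and trivial on $L\cap K$. Every sequence in $\mathcal A$ that tends to $A_\fq$ has such a subsequence, and the unitary dual is second countable. So all members of $\mathcal A$ in some neighbourhood of $A_\fq$ are of this form.

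If the centre of $L$ is compact, then $\chi_j=1$. This is the first part of Conjecture \ref{conj}. In general, suppose that $\chi_j\neq1$. The infinitesimal character of $\pi_j$ is not real, so the complex $C^*(\pi_j)$ is acyclic by Wigner's lemma. Since $\pi_j$ and $A_\fq$ have the same $K$-types, (C3) gives $C^{R(\fq)-1}(\pi_j)=0$ and $C^{R(\fq)}(\pi_j)\neq0$. The differential is therefore non-zero in degree $R(\fq)$. This is the second part.

Theorem \ref{T2} is proved. If $G$ has no factor of type E or F, then no $\fq$ is critical, and Theorem \ref{T1} follows. \eop

\noindent{\bf Remarks.} {\bf 1.} Theorem \ref{struct} applies to every regular integral $\Lambda$, and so to cohomology with arbitrary finite-dimensional coefficients.

{\bf 2.} For critical $\fq$, our argument leads to a split group of type E or F over a totally imaginary field. The local components that remain to be excluded are induced from complementary series of $SL(2,\C)$ near their endpoint. These representations are unitary, so unitarity can say no more. One would need an analogue of the Luo--Rudnick--Sarnak bound for these four types, and we do not have one.

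\section{Cohomological applications}

\paragraph{Proof of Theorem \ref{T3}.} Let $\sG$ be the identity component of the isometry group of $X$, and let $\Omega$ be its Casimir operator. By Kuga's lemma, the spectrum on $k$-forms of any congruence quotient lies in the closure of the set of numbers $-\pi(\Omega)$, where $\pi\in\mathcal A$ and $C^k(\pi)\neq0$. If there is no uniform gap in degree $k$, we obtain a sequence $\pi_j\in\mathcal A$ with $0<-\pi_j(\Omega)\to0$. We may assume that the $\pi_j$ contain a common $K$-type $\mu\subset\bigwedge^k\fp$.

The first derivatives of a unit vector of type $\mu$ in $\pi_j$ are bounded in terms of $\mu$ and $\pi_j(\Omega)$. Let $e_\mu$ be the idempotent attached to $\mu$, and let $h\geq0$ be a test function of integral $1$ supported sufficiently near the identity. Then $\|\pi_j(h*e_\mu)\|\geq\frac12$ for all $j$. This inequality defines a quasi-compact subset of the unitary dual \cite[3.3.7]{Di}. So a subsequence tends to a representation $\pi$ that contains $\mu$ and has $\pi(\Omega)=0$. Such a $\pi$ is cohomological, and its infinitesimal character is $\rho$.

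We may therefore apply Theorem \ref{struct} and write $\pi_j=\cR_{\fq'}(\tau_j)$. Since $\pi_j(\Omega)\neq0$, the representation $\tau_j$ is not trivial. Hence $L'$ has a non-compact centre or $\fl'_0$ has a critical ideal, and $R(\fq')\geq k(X)$. By (\ref{Ktypes}), $\mu$ appears in some $A_{\fq_1}$ with $\fq_1\subset\fq'$. Then (C3) gives
$$\min(k,\dim X-k)\geq R(\fq_1)\geq R(\fq')\geq k(X),$$
as required. \eop

Let us check the examples of the introduction. If $\sG$ has a discrete series, then every $L$ contains a compact Cartan subgroup. So $L$ has a compact centre and no factor $SL(2,\C)$. In the absence of factors of type E or F this gives $k(X)=\infty$. For the Cayley plane, $L$ has real rank at most one. A critical ideal then forces $\dim(\fl\cap\fp)=2$, and so $R(\fq)=(16-2)/2=7$. For real hyperbolic $7$-space, a non-compact centre forces $\dim(\fl\cap\fp)=1$, and so $R(\fq)=3$.

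\paragraph{Construction of cohomology classes.} Isolation turns the weak containments of Burger, Li and Sarnak into actual automorphic forms. This was the purpose of Conjecture \ref{conj}.

\begin{cor}
Let $G$ be a semisimple group over $\Q$. Suppose that $\fq$ is not critical and that $L$ has a compact centre. Suppose also that $A_\fq$ is weakly contained in one of the following:
\begin{enumerate}
\item the representation induced from a member of $\widehat H_{\Aut}$, for a semisimple $\Q$-subgroup $H\subset G$; for example, $L^2(H(\R)^0\backslash G(\R)^0)$;
\item the restriction of a member of $\widehat H_{\Aut}$, for a semisimple $\Q$-group $H\supset G$.
\end{enumerate}
Then $A_\fq$ appears {\bf discretely} in $L^2(\Gamma\backslash G(\R)^0)$ for some congruence subgroup $\Gamma$ of $G$.
\end{cor}

\pf In both cases $A_\fq\in\widehat G_{\Aut}$, by \cite{BLS,BS}. It is an isolated point of this set by Theorem \ref{T2}. It therefore lies in the support of one $L^2(\Gamma\backslash G(\R)^0)$ and is isolated in that support. So it is an atom of the spectral measure. \eop

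In the same way, Propositions 4.7 and 4.8 of \cite{Be}, on totally geodesic cycles and on the restriction of cohomology classes, assume isolation under the condition $d=0$. By Theorem \ref{T2} this hypothesis holds for every non-critical representation, and in particular always holds when there is no factor of type E or F.

\begin{thebibliography}{99}\small
\bibitem{Ar1} J. Arthur, A stable trace formula III, {\it Ann. of Math.} 158 (2003).
\bibitem{Ar2} J. Arthur, {\it The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem{Be} N. Bergeron, Repr\'esentations cohomologiques isol\'ees, applications cohomologiques, arXiv:math/0511689.
\bibitem{BC1} N. Bergeron, L. Clozel, {\it Spectre automorphe des vari\'et\'es hyperboliques et applications topologiques}, Ast\'erisque 303, 2005.
\bibitem{BC2} N. Bergeron, L. Clozel, Quelques cons\'equences des travaux d'Arthur pour le spectre et la topologie des vari\'et\'es hyperboliques, {\it Invent. Math.} 192 (2013).
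\bibitem{BC3} N. Bergeron, L. Clozel, Sur le spectre et la topologie des vari\'et\'es hyperboliques de congruence : les cas complexe et quaternionien, arXiv:1406.3765.
\bibitem{BC4} N. Bergeron, L. Clozel, Sur la cohomologie des vari\'et\'es hyperboliques de dimension 7 trialitaires, {\it Israel J. Math.} 222 (2017).
\bibitem{BLS} M. Burger, J.-S. Li, P. Sarnak, Ramanujan duals and automorphic spectrum, {\it Bull. Amer. Math. Soc.} 26 (1992).
\bibitem{BS} M. Burger, P. Sarnak, Ramanujan duals II, {\it Invent. Math.} 106 (1991).
\bibitem{CL} P.-H. Chaudouard, G. Laumon, Le lemme fondamental pond\'er\'e I, {\it Compos. Math.} 146 (2010); II, {\it Ann. of Math.} 176 (2012).
\bibitem{Cl} L. Clozel, D\'emonstration de la conjecture $\tau$, {\it Invent. Math.} 151 (2003).
\bibitem{Di} J. Dixmier, {\it Les $C^*$-alg\`ebres et leurs repr\'esentations}, Gauthier-Villars, 1969.
\bibitem{Fe} A. Ferrari, Th\'eor\`eme de l'indice et formule des traces, {\it Manuscripta Math.} 124 (2007).
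\bibitem{HD} C. Halleck-Dub\'e, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.
\bibitem{KV} A. Knapp, D. Vogan, {\it Cohomological induction and unitary representations}, Princeton Univ. Press, 1995.
\bibitem{KS} R. Kottwitz, D. Shelstad, {\it Foundations of twisted endoscopy}, Ast\'erisque 255, 1999.
\bibitem{La} J.-P. Labesse, {\it Cohomologie, stabilisation et changement de base}, Ast\'erisque 257, 1999.
\bibitem{LRS} W. Luo, Z. Rudnick, P. Sarnak, On the generalized Ramanujan conjecture for $GL(n)$, Proc. Sympos. Pure Math. 66, Part 2, 1999.
\bibitem{MW1} C. M\oe glin, J.-L. Waldspurger, Le spectre r\'esiduel de $GL(n)$, {\it Ann. Sci. \'Ecole Norm. Sup.} 22 (1989).
\bibitem{MW2} C. M\oe glin, J.-L. Waldspurger, {\it Stabilisation de la formule des traces tordue}, Progr. Math. 316--317, 2016. Chapter X is arXiv:1412.2981.
\bibitem{MS} W. M\"uller, B. Speh, Absolute convergence of the spectral side of the Arthur trace formula for $GL_n$, {\it Geom. Funct. Anal.} 14 (2004).
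\bibitem{Ngo} B. C. Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie, {\it Publ. Math. IH\'ES} 111 (2010).
\bibitem{SR} S. Salamanca-Riba, On the unitary dual of real reductive Lie groups and the $A_\fq(\lambda)$ modules: the strongly regular case, {\it Duke Math. J.} 96 (1999).
\bibitem{Sh} S. W. Shin, Weak transfer from classical groups to general linear groups, {\it Essential Number Theory} 3 (2024).
\bibitem{SV} B. Speh, D. Vogan, Reducibility of generalized principal series representations, {\it Acta Math.} 145 (1980).
\bibitem{V1} D. Vogan, {\it Representations of real reductive Lie groups}, Progr. Math. 15, 1981.
\bibitem{V2} D. Vogan, Unitarizability of certain series of representations, {\it Ann. of Math.} 120 (1984).
\bibitem{V3} D. Vogan, Isolated unitary representations, in {\it Automorphic forms and applications}, IAS/Park City Math. Ser. 12, 2007.
\bibitem{VZ} D. Vogan, G. Zuckerman, Unitary representations with non-zero cohomology, {\it Compositio Math.} 53 (1984).
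\bibitem{W} J.-L. Waldspurger, {\it L'endoscopie tordue n'est pas si tordue}, Mem. Amer. Math. Soc. 194, 2008.
\end{thebibliography}

\end{document}
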